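\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\oO}{\mathcal{O}}
\newcommand{\aA}{\mathcal{A}}
\newcommand{\zZ}{\mathcal{Z}}
\newcommand{\iI}{\mathcal{I}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Ob}{\mathrm{Ob}}
\newcommand{\bOb}{\overline{\mathrm{Ob}}}
\newcommand{\RHom}{\mathbf{R}\mathcal{H}om}
\DeclareMathOperator{\Hilb}{Hilb}
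\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Zero-dimensional DT invariants of arbitrary 4-folds]{Zero-dimensional Donaldson-Thomas invariants\\ of arbitrary 4-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a virtual class of dimension $n$ on the Hilbert scheme of $n$ points of any smooth quasi-projective 4-fold $X$. The class is canonical and deformation invariant, and it equals the $\mathrm{DT}_4$ virtual class when $X$ is projective and Calabi-Yau. For every line bundle $L$ on a projective $X$, we prove that the integrals of $e(L^{[n]})$ have generating series $M(-q)^{\int_X c_1(L)\,c_3(T_X\otimes K_X^{1/4})}$, where $M$ is the MacMahon function. This removes the Calabi-Yau hypothesis from the formula conjectured by Cao and Kool. The identity holds already for zero-cycles on symmetric products.

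The construction rests on a symmetry of the intrinsic normal cone of the Hilbert scheme, valid in every dimension, which allows one to twist the cone by a square root of $K_X$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}

Let $M(q)=\prod_{k\geqslant1}(1-q^k)^{-k}$. The Hilbert schemes of points of a smooth projective 3-fold $Y$ have virtual classes of dimension zero, and
\begin{equation}\label{MNOP}
\sum_{n\geqslant0}q^n\deg\,[\Hilb^n(Y)]^{\vir}=M(-q)^{\int_Yc_3(T_Y\otimes K_Y)}.
\end{equation}
Maulik-Nekrasov-Okounkov-Pandharipande found this formula and proved it for toric $Y$ \cite[II, Thm.~2]{MNOP}. The general case is due to Li \cite{Li} and Levine-Pandharipande \cite{LP}. No assumption on $K_Y$ is needed.

In dimension four, virtual classes were constructed by Cao-Leung \cite{CL}, Borisov-Joyce \cite{BJ} and Oh-Thomas \cite{OT1} under the assumption that the canonical bundle is trivial. For a line bundle $L$ on a projective Calabi-Yau 4-fold $X$, let $L^{[n]}$ be the tautological bundle, whose fibre at $Z$ is $H^0(L|_Z)$. Cao and Kool \cite[Conj.~1.2]{CK} conjectured that, for suitable orientations,
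\begin{equation}\label{CK}
\sum_{n\geqslant0}q^n\int_{[\Hilb^n(X)]^{\vir}}e(L^{[n]})=M(-q)^{\int_Xc_1(L)\,c_3(T_X)}.
\end{equation}
Park \cite{Park} and Cao-Qu \cite{CQ} proved this when $L$ comes from a smooth connected divisor. Bojko \cite{Boj} deduced the general case from a wall-crossing formula, for which see \cite{BKLT}. The version for $\CC^4$ is proved in \cite{CZZ,KR}, and the theory has been extended to log Calabi-Yau pairs \cite{CZZ,Liu}.

In all of these works, a volume form, possibly with logarithmic poles, provides the quadratic form from which the virtual class is built. We show that no volume form is needed for Hilbert schemes of points. Both the virtual class and formula \eqref{CK} extend to every smooth projective 4-fold, which gives the four-dimensional theory the same generality as \eqref{MNOP}.

\subsection{The virtual class}

Let $Z$ be a finite subscheme of a smooth 4-fold $X$. Serre duality always gives a quadratic form on $\Ext^2(\oO_Z,\oO_Z\otimes K_X^{1/2})$. The obstructions, however, lie in
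$$\Ob_Z:=\Ext^2(\oO_Z,\oO_Z),$$
and the two spaces are identified only up to a unit of $H^0(\oO_Z)$. Our starting point is that the intrinsic normal cone does not see this ambiguity.

\begin{thm}[Theorem \ref{units}]
Let $Z$ be a finite subscheme of a smooth variety of any dimension. The cone in $\Ob_Z$ defined by the intrinsic normal cone of the Hilbert scheme is invariant under multiplication by $H^0(\oO_Z)^\times$.
\end{thm}

The fundamental cycle of the cone can therefore be twisted by a line bundle on $X$, and even by a square root of one. After twisting by $K_X^{1/2}$, it becomes an isotropic cycle, to which the square root Gysin map of Oh-Thomas applies.

\begin{thm}[Definition \ref{def4}, Theorem \ref{properties}]\label{intro class}
For every smooth quasi-projective 4-fold $X$ and every $n$, there is a class
$$[\Hilb^n(X)]^{\vir}\in A_n(\Hilb^n(X))_\QQ,$$
depending on no choices, with the following properties.
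\begin{enumerate}
\item[(a)] It is compatible with isomorphisms and with restriction to open subsets of $X$.
\item[(b)] It is deformation invariant in smooth projective families.
\item[(c)] If $X$ is projective and $K_X\cong\oO_X$, it is the Oh-Thomas class for a suitable orientation.
\end{enumerate}
\end{thm}

We do not assume that $K_X$ has a square root on $X$.

\subsection{The generating series}

Write $c_i=c_i(T_X)$ and put
$$\gamma(X):=c_3(T_X\otimes K_X^{1/4})=c_3-\tfrac12c_1c_2+\tfrac18c_1^3.$$

\begin{thm}[Theorem \ref{main}]\label{intro main}
For every smooth projective 4-fold $X$ and every line bundle $L$ on $X$,
$$\sum_{n\geqslant0}q^n\int_{[\Hilb^n(X)]^{\vir}}e(L^{[n]})=M(-q)^{\int_Xc_1(L)\,\gamma(X)}.$$
This identity lifts to the groups $A_0(\Sym^nX)_\QQ$.
\end{thm}

For example, $(\PP^4,\oO(k))$ gives $M(-q)^{5k/8}$. For a smooth hypersurface of degree $m$ in $\PP^5$ and $L=\oO(1)$, the exponent is $m(2-m)(5m^2-8m+8)/8$. The Oh-Thomas and Borisov-Joyce classes agree in rational homology \cite{OT2}, so the Calabi-Yau case of Theorem \ref{intro main} is \eqref{CK}. Our proof does not use that case, nor any wall-crossing.

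\subsection{Twisted invariants of 3-folds}

As in \cite{CK,Park,CQ}, the Euler class of $L^{[n]}$ reduces the calculation to a smooth divisor $D\subseteq X$. What appears on $\Hilb^n(D)$ is now the twist of the usual virtual class by $K_X^{1/2}|_D$. We therefore determine all twisted classes of a 3-fold.

\begin{thm}[Theorem \ref{three}]
Let $Y$ be a smooth projective 3-fold, and let $N$ be a line bundle on $Y$ or a formal square root of one. Then
$$\sum_{n\geqslant0}q^n\deg\,[\Hilb^n(Y)]^{\vir}_N=M(-q)^{\int_Yc_3(T_Y\otimes K_Y\otimes N^{-1})}.$$
\end{thm}

For $N=\oO_Y$ this is \eqref{MNOP}, whose case $Y=\PP^3$ is our only enumerative input. For $N=K_Y$ the right hand side is the series of weighted Euler characteristics of Behrend-Fantechi \cite{BF2}, which was refined to classes on symmetric products in \cite{CMOSY}.

Several of our tools are borrowed. Treating the intrinsic normal cone one component at a time, on blow-ups, follows Behrend \cite{Beh}. The local model in dimension four is that of Kool-Rennemo \cite{KR}. The localization in Section \ref{sec3} is close in spirit to \cite{Beh} and to cosection localization \cite{KL}.

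We twist only the cycle of the cone. We do not claim that the twisted cone comes from an obstruction theory, and we obtain no $K$-theoretic refinement. The argument also uses in an essential way that $Z$ is finite.

\subsection*{Conventions} Schemes and stacks are of finite type over $\CC$. From now on Chow groups have rational coefficients. For stacks we use those of \cite{Kre}.

\section{The obstruction cone}

\subsection{Preparation on obstruction theories}

Let $X$ be a smooth quasi-projective variety of dimension $d\geqslant2$. Put $H=\Hilb^n(X)$, let $\zZ\subseteq X\times H$ be the universal subscheme, and let $\pi$ be the projection to $H$. Define
$$\aA:=\pi_*\oO_\zZ,\qquad \sE:=\RHom_\pi(\oO_\zZ,\oO_\zZ).$$
For $T\to H$, let $\Ob_T$ be the second cohomology sheaf of the derived pull-back of $\sE$. It is a module over $\aA_T$.

We recall the description by commuting matrices. Let $W$ be the non-commutative Hilbert scheme. It is the smooth variety of $n\times n$ matrices $X_1,\ldots,X_d$ with a cyclic vector, modulo $GL_n$. We denote its tautological rank $n$ bundle by $\aA$ as well. Let $e_1,\ldots,e_d$ be the standard basis of $\CC^d$, and put
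$$\sK^i:=\End(\aA)\otimes\Lambda^i\CC^d,\qquad \mathbf X:=\sum_iX_ie_i,\qquad s:=\mathbf X\wedge\mathbf X=\sum_{i<j}[X_i,X_j]\,e_i\wedge e_j.$$
The zero scheme of $s$ is $\Hilb^n(\CC^d)$. On it, the graded commutator with $\mathbf X$ is a differential $b^i:\sK^i\to\sK^{i+1}$.

A \emph{chart at} $Z\in H$ is an \'etale map $x=(x_1,\ldots,x_d):U\to\CC^d$, defined on an affine neighbourhood of $Z$, which embeds $Z$. Any $d$ sufficiently general functions give one. The subschemes of $U$ embedded by $x$ form an open subset $H_x\subseteq H$, and $H_x\to\Hilb^n(\CC^d)$ is \'etale. We pull $\sK^\bullet$ back to $H_x$. Resolving $\oO_\zZ$ by the Koszul complex of the operators $x_i-X_i$ gives the following standard facts, in which we suppress universal signs.
\begin{enumerate}
\item[(K1)] $\sK^\bullet$ represents $\sE|_{H_x}$. The algebra $\aA$ acts by left multiplication, and the Yoneda product is the product of $\sK^\bullet$. If $K_X$ is trivialized by $dx:=dx_1\wedge\cdots\wedge dx_d$, the Serre trace is the matrix trace on $\sK^d$.
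\item[(K2)] The obstruction to extending a deformation of the sheaf $\oO_Z$ over a small extension is the class of $s$, evaluated on any lift of the matrices. Indeed, $s$ is the square of the lifted Koszul differential.
\item[(K3)] The maps $b^0$ and $b^{d-1}$ have constant rank $n^2-n$, because $\oO_Z$ is cyclic and the two maps are dual.
\end{enumerate}

Let $\fC_H$ be the intrinsic normal cone \cite{BF1}. Let $C_x\subseteq\sK^2$ be the pull-back to $H_x$ of the normal cone of $\Hilb^n(\CC^d)$ in $W$, embedded by means of $s$. It has pure dimension $\dim W$, and $\fC_H|_{H_x}=[C_x/T_W]$. The bundle $T_W$ acts through the derivative of $s$, which has the same image as $b^1$. The identity $[\mathbf X,s]=0$ on $W$ shows that $C_x\subseteq\ker b^2$. Hence the points of $\fC_H$ over $Z$, up to isomorphism, form a subset
\begin{equation}\label{embed}
\Gamma(Z):=C_x|_Z\big/\operatorname{im}b^1\ \subseteq\ \Ob_Z.
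\end{equation}

A \emph{jet at} $Z$ is a morphism $j:\Spec\CC[t]/(t^k)\to H$ centred at $Z$, for some $k\geqslant1$. We write $\mathrm{ob}(j)\in\Ob_Z$ for the obstruction to extending the corresponding family of sheaves over $\CC[t]/(t^{k+1})$.

\begin{lem}\label{jets}
The set $\Gamma(Z)$ consists of the classes $\mathrm{ob}(j)$ of all jets at $Z$. The embedding \eqref{embed} of the points of $\fC_H$ over $Z$ into $\Ob_Z$ does not depend on the chart.
\end{lem}
\begin{proof}
Apply curve selection on the blow-up of $W$ along the zero scheme of $s$. It shows that the non-zero vectors of $C_x|_Z$ are exactly the leading coefficients $a$ in expansions $s(w(t))=at^k+\cdots$, where $w(t)$ is a formal arc in $W$ centred at $x(Z)$. Such an arc is a jet modulo $t^k$. Conversely, every jet lifts to an arc because $W$ is smooth. The first statement now follows from (K2).

The point of $\fC_H$ represented by $a$ is the intrinsic obstruction of this jet (cf.~\cite[Prop.~4.7]{BF1}). It is sent to $\mathrm{ob}(j)$, which is defined without a chart.
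\end{proof}

\subsection{Invariance under units}

\begin{thm}\label{units}
For every $Z\in H$, the set $\Gamma(Z)\subseteq\Ob_Z$ is invariant under $H^0(\oO_Z)^\times$.
\end{thm}
\begin{proof}
Let $a=\mathrm{ob}(j)$ for a jet $j$ over $\CC[t]/(t^k)$. Let $\Spec R$ be an affine neighbourhood of $Z$, and let $(P_\bullet,\partial_0)$ be a projective resolution of $\oO_Z$ over $R$. The flat family defined by $j$ is resolved by $P_\bullet[t]/(t^k)$ with a differential $\partial(t)=\sum_{i<k}\partial_it^i$, where the $\partial_i$ are $R$-linear. We have
$$\partial(t)^2\equiv\alpha\,t^k\pmod{t^{k+1}},$$
and $a$ is the class of the cocycle $\alpha$.

Let $u\in R$. Since the $\partial_i$ are $R$-linear, we may substitute $ut$ for $t$ and obtain
$$\partial(ut)^2\equiv u^k\alpha\,t^k\pmod{t^{k+1}}.$$
Thus $\partial(ut)$ is a differential on $P_\bullet[t]/(t^k)$ which reduces to $\partial_0$ modulo $t$. It therefore resolves a flat deformation of $\oO_Z$. By Nakayama's lemma this deformation is generated by a lift of $1$, so it defines a jet at $Z$. The obstruction class of this jet is $u^ka$.

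Every unit of the finite-dimensional $\CC$-algebra $H^0(\oO_Z)$ is a $k$th power, so Lemma \ref{jets} finishes the proof.
\end{proof}

Let $\fc$ be an irreducible component of $\fC_H$ and let $m_\fc$ be its multiplicity. Its image is an irreducible closed subvariety $V\subseteq H$. Let $V^\circ\subseteq V$ be a dense open subset on which the dimensions of all $\Ext^i(\oO_Z,\oO_Z)$ are constant, and put
$$r:=\dim\Ext^1(\oO_Z,\oO_Z)=\dim T_ZH\qquad(Z\in V^\circ).$$
By Lemma \ref{jets}, $\fc$ determines an integral closed subcone $\Gamma^\circ$ of the vector bundle $\Ob_{V^\circ}$. Since $b^1$ has rank $\dim W-r$ on $V^\circ$, we have $\dim\Gamma^\circ=r$. Serre duality and $\chi(\oO_Z,\oO_Z)=0$ give
\begin{equation}\label{ranks}
\operatorname{rk}\Ob_{V^\circ}=r\quad\text{if }d=3,\qquad \operatorname{rk}\Ob_{V^\circ}=2r-2n\quad\text{if }d=4.
\end{equation}

For $i=1,2$, consider the ideal of $\oO_V$ generated by the minors of $b^i$ whose size is the generic rank of $b^i$ on $V$. Locally, two free representatives of a perfect complex differ by split acyclic summands, so these two ideals are independent of the chart.

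\begin{defi}
A \emph{model} for $\fc$ is a projective birational morphism $T\to V$, with $T$ integral, on which both ideals become invertible. The \emph{minimal model} is the blow-up of their product. We write $p:T\to H$ for the induced map.
\end{defi}

On a model, Cramer's rule shows that $\ker b^2$ and the saturation $B$ of $\operatorname{im}b^1$ are subbundles of $\sK^2$. Hence
$$\bOb_T:=\Ob_T/\text{torsion}=\ker b^2/B$$
is a vector bundle on $T$ with an action of $\aA_T$. Its formation commutes with pull-back to a higher model. Let $\Gamma_T\subseteq\bOb_T$ be the closure of the generic fibre of $\Gamma^\circ$.

\begin{prop}\label{invariant}
The cone $\Gamma_T$ is invariant under the group scheme $\aA_T^\times$.
\end{prop}
\begin{proof}
The group scheme $\aA^\times$ is open in a vector bundle, so $\aA^\times\times_{V^\circ}\Gamma^\circ$ is irreducible. Its image under the action contains $\Gamma^\circ$. By Theorem \ref{units}, this image lies in $\bigcup_{Z\in V^\circ}\Gamma(Z)$. Since $\fc$ is a component of $\fC_H$, the cone $\Gamma^\circ$ is an irreducible component of this union. Hence the image equals $\Gamma^\circ$. Invariance passes to the closure, since $\aA_T^\times\times_T\Gamma_T$ is integral.
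\end{proof}

\subsection{Twisting}

An invertible $\aA_T$-module $\mathcal N$ is trivial locally on $T$, and two trivializations differ by a unit. By Proposition \ref{invariant}, the local copies of $\Gamma_T$ glue to a cone
$$\Gamma_T\otimes\mathcal N\ \subseteq\ \bOb_T\otimes\mathcal N.$$
Here and below, twists are tensor products over $\aA$. A line bundle $N$ on $X$ gives such a module $N^{[n]}$, and we write $\otimes N$ for the corresponding twist.

We also need square roots. Let $P$ be a line bundle on $X$. Let $\widehat H\to H$ be the stack of invertible $\aA$-modules $\theta$ with an isomorphism $\theta^{\otimes2}\cong P^{[n]}$. For a scheme $T$ over $H$, put $\widehat T=T\times_H\widehat H$.

\begin{lem}\label{gerbe}
The stack $\widehat T$ is Deligne-Mumford with affine diagonal. It is \'etale over $T$, and pull-back gives an isomorphism $A_*(T)\cong A_*(\widehat T)$.
\end{lem}
\begin{proof}
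The module $P^{[n]}$ is locally trivial, and squaring on $\aA^\times$ is \'etale and surjective. So $\widehat T$ is locally the classifying stack of the affine \'etale group scheme $\{u\in\aA_T:u^2=1\}$. Its integral closed substacks are therefore the preimages of the subvarieties of $T$. They have the same rational functions, with the same orders of vanishing. The rational Chow groups of a Deligne-Mumford stack are cycles modulo divisors of rational functions \cite[Thm.~2.1.12]{Kre}, which proves the last claim.
\end{proof}

We use this isomorphism without further mention. It commutes with projective push-forward and Gysin maps. For a model $T$, the universal $\theta$ gives a cone $\Gamma_T\otimes\theta\subseteq\bOb_T\otimes\theta$ over $\widehat T$. If $P=N^{\otimes2}$, then $N$ defines a section of $\widehat H\to H$, and pulling back along it replaces $\theta$ by $N$ everywhere.

\begin{lem}\label{splitting}
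Let $T$ be a variety over $H$ and let $F$ be a vector bundle on $T$ with an action of $\aA_T$. There exist a projective generically finite surjection $T'\to T$, line bundles $F_j$ on $T'$ and morphisms $y_j:T'\to X$ such that, for all $N$ and $P$,
$$e(F\otimes N)|_{T'}=\prod_j\big(c_1(F_j)+y_j^*c_1(N)\big),\qquad e(F\otimes\theta)|_{\widehat{T'}}=\prod_j\big(c_1(F_j)+\tfrac12y_j^*c_1(P)\big).$$
\end{lem}
\begin{proof}
Commuting matrices can be triangularized simultaneously. So the projective $T$-scheme of $\aA$-invariant complete flags in $F$ surjects onto $T$. Let $T'$ be a subvariety of it which is generically finite and surjective over $T$. The algebra $\aA$ acts on each graded piece $F_j$ through a homomorphism $\aA_{T'}\to\oO_{T'}$, that is, through a section of $\zZ_{T'}\to T'$. Let $y_j$ be its composition with the map to $X$. Twisting $F$ tensors $F_j$ with $y_j^*N$, respectively with a square root of $y_j^*P$.
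\end{proof}

\subsection{Ideal sheaves}

The usual virtual classes are defined by deforming the universal ideal sheaf $\iI$. The following family version of \cite[Lem.~2.6, 3.4]{CK} compares the two points of view.

\begin{lem}\label{ideal}
Let $X$ be projective of dimension $d\in\{3,4\}$. There is an isomorphism
$$\RHom_\pi(\iI,\iI)_0\cong\tau_{[1,d-1]}\sE.$$
Up to sign, it preserves obstruction classes and, if $d=4$ and $K_X\cong\oO_X$, the Serre pairings.
\end{lem}
\begin{proof}
Let $\partial:\oO_\zZ\to\iI[1]$ be the connecting map, and put $\mathsf N=\RHom_\pi(\iI,\oO_\zZ)[-1]$. Composition with $\partial$ on either side gives distinguished triangles
$$\mathsf N\to\sE\to\aA,\qquad \mathsf N\to\RHom_\pi(\iI,\iI)_0\to\RHom_\pi(\oO_\zZ,\oO)[1].$$
The first identifies $\mathsf N$ with $\tau_{\geqslant1}\sE$. The last term of the second is a vector bundle in degree $d-1$. Its connecting map to $\mathcal H^d(\mathsf N)=\mathcal H^d(\sE)$ is an isomorphism, being fibrewise dual to $\mathrm{Hom}(\oO_Z,K_X|_Z)\cong H^0(K_X|_Z)$. Hence $\tau_{\leqslant d-1}\mathsf N\cong\RHom_\pi(\iI,\iI)_0$. By (K3), these truncations commute with base change.

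The obstructions for the sheaves $I_Z$ and $\oO_Z$ are, up to sign, the two images of the obstruction for the quotient $\oO_X\to\oO_Z$, which lies in $\Ext^1(I_Z,\oO_Z)$. The two pairings pull back to $\tr(\partial a\,\partial a')$ and $\tr(a\partial\,a'\partial)$. They agree up to sign by cyclicity of the trace.
\end{proof}

\section{The 3-fold case}\label{sec3}

\subsection{Definition}

Let $Y$ be a smooth projective 3-fold, $H=\Hilb^n(Y)$, and $P$ a line bundle on $Y$. We write $N=P^{1/2}$ formally, with $c_1(N)=\frac12c_1(P)$.

\begin{defi}
The \emph{twisted virtual class} is
$$[H]^{\vir}_N:=\sum_\fc m_\fc\,p_*\,0^!_{\bOb_T\otimes\theta}[\Gamma_T\otimes\theta]\in A_0(H),$$
where $\fc$ runs over the components of $\fC_H$ and $T$ is a model for $\fc$.
\end{defi}

The dimension is zero by \eqref{ranks}. Any two models are dominated by a third, so their choice is irrelevant.

\begin{prop}\label{untwisted}
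For $P=\oO_Y$, this is the virtual class of \cite{MNOP}.
\end{prop}
\begin{proof}
That class is $0_E^![C]$, where $[E'\to E]$ is a locally free resolution of $\RHom_\pi(\iI,\iI)_0$ and $C\subseteq E$ is the preimage of $\fC_H$. By Lemma \ref{ideal}, on a model there is a surjection $E|_T\to\bOb_T$. The preimage of $\Gamma_T$ maps properly and birationally onto the component of $C$ corresponding to $\fc$. The claim follows since Gysin maps commute with proper push-forward and flat pull-back.
\end{proof}

In a chart, the equations $s=0$ define the critical locus of the function $\tr(X_1[X_2,X_3])$ on $W$. The normal cone of a critical locus is a conic Lagrangian in the cotangent bundle \cite[Thm.~4.9]{Beh}. So each of its components is generically a conormal bundle, and the general fibre of $\Gamma^\circ$ is a linear space.

After blowing up further, we may therefore assume that $\Gamma_T$ is a subbundle of $\bOb_T$. It is an $\aA$-submodule by Proposition \ref{invariant}, because $\aA$ is spanned by units. The quotient $Q_T:=\bOb_T/\Gamma_T$ has rank $\dim T$, and
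\begin{equation}\label{euler}
[H]^{\vir}_N=\sum_\fc m_\fc\,p_*\big(e(Q_T\otimes\theta)\cap[T]\big).
\end{equation}

\subsection{The generating series}

For a projective variety $Y$, addition of zero-cycles makes $\prod_nA_0(\Sym^nY)\,q^n$ into a commutative ring. Let $\Delta_m:Y\to\Sym^mY$ be the map $y\mapsto my$. For a series $f=\exp(\sum_{m\geqslant1}a_mq^m)$ with rational coefficients and $z\in A_0(Y)$, put
$$f^{\,z}:=\exp\Big(\sum_{m\geqslant1}a_m\,\Delta_{m*}(z)\,q^m\Big).$$
Then $f^{z+z'}=f^zf^{z'}$, and $f^{[y]}=f([y]q)$ for a point $y$. This operation commutes with push-forward, and taking degrees gives $f^{\deg z}$. We denote Hilbert-Chow morphisms by $\nu$.

\begin{thm}\label{three}
We have
$$\sum_{n\geqslant0}q^n\,\nu_*[\Hilb^n(Y)]^{\vir}_N=M(-q)^{c_3(T_Y\otimes K_Y\otimes N^{-1})}.$$
\end{thm}
\begin{proof}
In the first two steps we assume that $N$ is a line bundle and that $\Lambda^2T_Y\otimes N$ is globally generated. A general section $\beta$ of this bundle has a finite set $\Sigma$ of zeros, all non-degenerate.

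\smallskip\noindent\emph{Step 1: localization to $\Sigma$.}
Vector fields deform subschemes, which gives an $\aA$-linear map $T_Y^{[n]}\to\mathcal H^1(\sE)$. In a chart it sends $\partial/\partial x_i$ to $\mathrm{id}\otimes e_i$. Taking Yoneda products, $\beta$ gives a section of $\Ob_T\otimes N$ on each model, and hence a section $\overline\beta$ of $Q_T\otimes N$. In a chart on which $N$ is trivial, $\overline\beta$ is represented by $\sum_{i<j}\beta_{ij}\,e_i\wedge e_j$, where the coefficients $\beta_{ij}$ of $\beta$ act on $\aA$ by multiplication.

We claim that $\overline\beta$ can vanish only over subschemes supported in $\Sigma$. Suppose $y\in\Supp Z$ and $\beta(y)\neq0$. Choose a chart at $Z$ such that $x_1$ is injective on $\Supp Z$ and $\beta_{12}(y)\neq0$. Choose a polynomial $f$ such that $f(x_1)$ equals $1$ at $y$ and vanishes at the other points of $\Supp Z$. Consider the linear form
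$$\lambda:\sK^2\to\oO,\qquad\lambda\Big(\sum_{i<j} a_{ij}\,e_i\wedge e_j\Big)=\tr\big(f(X_1)\,a_{12}\big).$$
On all of $W$ we have $\lambda(s)=\tr(f(X_1)[X_1,X_2])=0$. So $\lambda$ vanishes on $C_x$, and it descends to $Q_T$. At any point of $T$ over $Z$,
$$\lambda(\overline\beta)=\tr\big(f(x_1)\beta_{12}\,\big|\,H^0(\oO_Z)\big)=\mathrm{length}(\oO_{Z,y})\cdot\beta_{12}(y)\neq0.$$
This proves the claim.

The Euler classes in \eqref{euler} thus localize \cite[Sect.~14.1]{Ful} to the fibres of $\nu\circ p$ over the finitely many cycles $\zeta=\sum_{y\in\Sigma}n_yy$ of degree $n$. Let $w(\zeta)$ be the degree of the part over $\zeta$, summed over $\fc$ with weights $m_\fc$. Then
$$\nu_*[H]^{\vir}_N=\sum_\zeta w(\zeta)\,[\zeta].$$

\smallskip\noindent\emph{Step 2: the local contributions are universal.}
The number $w(\zeta)$ can be computed on any \'etale neighbourhood of $\nu^{-1}(\zeta)$. One such neighbourhood is the locus of disjoint subschemes in $\prod_{y\in\Sigma}\Hilb^{n_y}(Y)$. On it, $\sE$ is the direct sum of the complexes of the factors, and the intrinsic normal cone is the product of their cones \cite[Sect.~3]{BF1}. Its components are therefore products, multiplicities multiply, and we may use products of models. Both $Q_T$ and $\overline\beta$ are then direct sums. Hence $w(\zeta)=\prod_yw(n_yy)$.

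Now fix $y\in\Sigma$ and $m\geqslant1$. Trivialize $N$ near $y$ and choose an \'etale map $x:U\to\CC^3$ with $x^{-1}(0)=\{y\}$. Writing $\partial_i=\partial/\partial x_i$, put
$$\beta_0=x_1\,\partial_2\wedge\partial_3+x_2\,\partial_3\wedge\partial_1+x_3\,\partial_1\wedge\partial_2,\qquad\beta_t=(1-t)\beta_0+t\beta.$$
The zero of $\beta_t$ at $y$ is non-degenerate for $t$ in a Zariski open set $S\subseteq\CC$ containing $0$ and $1$. So $\{y\}\times S$ is open and closed in the zero locus of this family. By Step 1, the zeros of $\overline\beta_t$ over the cycle $my$ form an open and closed subset of all its zeros, and this subset is proper over $S$. By conservation of number, $w(my)$ is the same for $\beta$ and $\beta_0$. For $\beta_0$ it can be computed on $\Hilb^m(\CC^3)$. Thus $w(my)=w_m$ depends only on $m$.

With $\mathsf w(q)=1+\sum_{m\geqslant1}w_mq^m$, we have shown that
\begin{equation}\label{universal}
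\sum_nq^n\,\nu_*[\Hilb^n(Y)]^{\vir}_N=\prod_{y\in\Sigma}\mathsf w([y]q)=\mathsf w^{\,c_3(\Lambda^2T_Y\otimes N)}.
\end{equation}

\smallskip\noindent\emph{Step 3: arbitrary twists.}
By \eqref{euler} and Lemma \ref{splitting}, each coefficient on the left of \eqref{universal} is a polynomial function of $c_1(N)\in\Pic(Y)_\QQ$. The same polynomial computes the class for formal square roots. The coefficients of the last expression in \eqref{universal} are also polynomial in $c_1(N)$. Let $P$ be arbitrary and $G$ ample. The two agree at $N=P^a\otimes G^b$ for every integer $a$ and all sufficiently large $b$. These pairs $(a,b)$ are Zariski dense, so they agree at $(\frac12,0)$.

Finally, $\Lambda^2T_Y\cong(T_Y\otimes K_Y)^\vee$, so the exponent in \eqref{universal} is $-c_3(T_Y\otimes K_Y\otimes N^{-1})$. Take $Y=\PP^3$ and $N=\oO$. Proposition \ref{untwisted} and \eqref{MNOP} give $\mathsf w^{20}=M(-q)^{-20}$, so $\mathsf w=M(-q)^{-1}$.
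\end{proof}

\section{The 4-fold case}

\subsection{Review of square root Euler classes}

Let $F$ be a vector bundle of rank $2k$ with a non-degenerate quadratic form. The maximal isotropic subspaces of a fibre form two families. Two such subspaces lie in the same family if and only if their intersection has even codimension in each. An \emph{orientation} is a continuous choice of one family, whose members are called \emph{positive}. If $B\subseteq F$ is an isotropic subbundle, we orient $B^\perp/B$ by calling a maximal isotropic subspace positive when its preimage in $F$ is positive.

An oriented $F$ has the Edidin-Graham class $\sqrt e(F)$ of degree $k$ \cite{EG}. For an isotropic cone $\Gamma\subseteq F$ over a base $T$, there is a map $\sqrt{0}^{\,!}_F:A_*(\Gamma)\to A_{*-k}(T)$ \cite[Sect.~3]{OT1}. On cycles in the zero section it is $\sqrt e(F)$. If $\Gamma$ is integral and not contained in the zero section, then
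$$\sqrt{0}^{\,!}_F[\Gamma]=\rho_*\big(\sqrt e(\ell^\perp/\ell)\cap[\PP\Gamma]\big),$$
where $\rho:\PP\Gamma\to T$ is the projection and $\ell$ is the tautological line \cite[Def.~4.1]{KP}. We use the following properties \cite[Lem.~4.4, 4.5]{KP}.
\begin{enumerate}
\item[(E1)] The map $\sqrt{0}^{\,!}_F$ commutes with projective push-forward, flat pull-back and Gysin maps of regular embeddings.
\item[(E2)] If $\Gamma$ lies in a positive maximal isotropic subbundle $\Lambda$, then $\sqrt{0}^{\,!}_F[\Gamma]=0^!_\Lambda[\Gamma]$.
\item[(E3)] If $\Gamma'\subseteq B^\perp$ is the preimage of an isotropic cone $\Gamma\subseteq B^\perp/B$, then $\sqrt{0}^{\,!}_F[\Gamma']=\sqrt{0}^{\,!}_{B^\perp/B}[\Gamma]$.
\end{enumerate}
These operations are built from Chern classes on towers of quadric bundles and from blow-ups. They are defined, with the same properties, on the stacks of Lemma \ref{gerbe}, which need not be separated; see \cite{Kre} and \cite[App.~A]{Park}. If $K_X$ has a square root, only schemes are needed below.

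\subsection{Quadratic form and orientation}

Let $X$ be a smooth quasi-projective 4-fold and $H=\Hilb^n(X)$. From now on $P=K_X$. For any $T\to H$, the Yoneda product and the Serre trace give a pairing
$$(\Ob_T\otimes\theta)\times(\Ob_T\otimes\theta)\longrightarrow\mathcal H^4(\sE|_T)\otimes K_X\longrightarrow\oO_{\widehat T}.$$
A \emph{spin chart} is a chart $x$ together with a local generator $\vartheta$ of $\theta$ such that $\vartheta^2=dx$. Spin charts exist \'etale locally on $\widehat H$. By (K1), in a spin chart the pairing is induced by the non-degenerate symmetric form $\tr(a\wedge a')$ on $\sK^2$.

The maps $b^1$ and $b^2$ are adjoint up to sign. On a model we therefore have $\ker b^2=B^\perp$, and in a spin chart
$$\bOb_T\otimes\theta\cong B^\perp/B.$$
So $\bOb_T\otimes\theta$ is an orthogonal bundle. Moreover, on $W$ we have
$$\tr(s\wedge s)=\sum_{\sigma\in S_4}\mathrm{sgn}(\sigma)\tr\big(X_{\sigma(1)}X_{\sigma(2)}X_{\sigma(3)}X_{\sigma(4)}\big)=0,$$
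since the trace is cyclic and a 4-cycle is odd. Hence $C_x$ is isotropic, and so is $\Gamma_T\otimes\theta$.

We orient $\sK^2$ by declaring
\begin{equation}\label{positive}
\End(\aA)\otimes\Lambda^2\langle e_1,e_2,e_3\rangle
\end{equation}
to be positive. By reduction, a spin chart then orients $\bOb_T\otimes\theta$. It also orients $\Ob_Z\otimes\theta$ at each closed point $(Z,\theta)$.

\begin{lem}\label{orientation}
These orientations do not depend on the spin chart.
\end{lem}
\begin{proof}
Two orientations of $\bOb_T\otimes\theta$ agree if they agree on a dense open subset. It therefore suffices to treat the fixed quadratic space $\Ob_Z\otimes\theta$.

Take two spin charts at $Z$, defined on a common affine neighbourhood $U$. Choose a finite-dimensional subspace of $\oO(U)^4$ which contains both charts and surjects onto $H^0(\oO_U/I_Z^2)^4$. Its elements which are charts at $Z$, after shrinking $U$, form a Zariski open subset $J$. Membership of $J$ and the form $dx|_Z$ depend only on $x$ modulo $I_Z^2$. The pairs $(x,\vartheta)$ form a covering $\widetilde J\to J$ with group $\{\pm1\}^{\Supp Z}$. The Koszul resolution varies algebraically with $x$, so the orientation is locally constant on $\widetilde J$.

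It remains to show that $\widetilde J$ is connected. The base $J$ is connected. Fix $x\in J$ and $y\in\Supp Z$. Modulo $I_Z^2$, replace $x_1$ at $y$ by
$$x_1(y)+\exp(2\pi\sqrt{-1}\,\varphi)\,\big(x_1-x_1(y)\big),\qquad0\leqslant\varphi\leqslant1,$$
and leave everything else unchanged. This loop lifts to a loop in $J$. Along it, $dx|_Z$ turns once around at $y$ and is constant at the other points. Its monodromy changes the sign of $\vartheta$ at $y$ only. These monodromies generate the covering group.
\end{proof}

\subsection{Definition and first properties}

\begin{defi}\label{def4}
The \emph{virtual class} of the Hilbert scheme of $n$ points on a smooth quasi-projective 4-fold $X$ is
$$[H]^{\vir}:=\sum_\fc m_\fc\,p_*\sqrt{0}^{\,!}_{\bOb_T\otimes\theta}[\Gamma_T\otimes\theta]\in A_n(H),$$
where $\fc$ runs over the components of $\fC_H$ and $T$ is a model for $\fc$.
\end{defi}

By \eqref{ranks}, every term has dimension $r-(r-n)=n$. By (E1), it is independent of the model.

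\begin{exam}\label{roots}
For $n\leqslant3$ the scheme $H$ is smooth, and $[H]^{\vir}=\sqrt e(\Ob_H\otimes\theta)\cap[H]$. For $n=1$ we have $\Ob_H=\Lambda^2T_X$. Let $\epsilon_1,\ldots,\epsilon_4$ be the Chern roots of $T_X$ and put $\delta_i=\epsilon_i-c_1/4$. Since $\sum\delta_i=0$,
\begin{equation}\label{gamma}
\gamma(X)=\sum_{i<j<k}\delta_i\delta_j\delta_k=\prod_{i=1}^3(\delta_i+\delta_4)=-\prod_{1\leqslant i<j\leqslant3}(\delta_i+\delta_j).
\end{equation}
The twist of \eqref{positive} has Chern roots $\delta_i+\delta_j$ with $i<j\leqslant3$. Hence $[\Hilb^1(X)]^{\vir}=-\gamma(X)$.
\end{exam}

\begin{thm}\label{properties}\hfill
\begin{enumerate}
\item[(a)] The virtual class is compatible with isomorphisms and with restriction to open subsets of $X$.
\item[(b)] Let $\mathcal X\to S$ be a smooth projective family of 4-folds over a smooth variety. There is a class in $A_{n+\dim S}(\Hilb^n(\mathcal X/S))$ whose Gysin restriction to each fibre is the virtual class of that fibre.
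\item[(c)] If $X$ is projective and $K_X\cong\oO_X$, then $[H]^{\vir}$ is the Oh-Thomas class for a suitable orientation.
\end{enumerate}
\end{thm}
\begin{proof}
(a) The minimal models, the bundles, the cones and the orientations are all intrinsic and local on $H$.

(b) Repeat the construction with the relative intrinsic normal cone and $K_{\mathcal X/S}$. A relative chart gives an \'etale map from an open subset of $\Hilb^n(\mathcal X/S)$ to $\Hilb^n(\CC^4)\times S$, and both $\sK^\bullet$ and $C_x$ are pulled back from the first factor. Lemmas \ref{jets} and \ref{orientation} and Theorem \ref{units} concern one closed point at a time, so they still apply. The minimal models and their twisted cones are \'etale locally products with $S$. Their Gysin restrictions to a fibre are therefore the corresponding cycles of that fibre, with the same multiplicities. Now apply (E1).

(c) A volume form lets us take $\theta=\aA$. By Lemma \ref{ideal}, the self-dual complex used by Oh-Thomas is $\tau_{[1,3]}\sE$. A sign in the pairing is harmless, since multiplication by $\sqrt{-1}$ removes it and preserves cones. In a spin chart this complex has a self-dual resolution with middle term $\sK^2$, which we have oriented. By Lemma \ref{orientation} these local orientations agree at every closed point, so they glue.

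The Oh-Thomas class for this orientation is $\sqrt{0}^{\,!}_E[C]$. Here $[E'\to E\to E'^\vee]$ is a global self-dual resolution, and $C\subseteq E$ is the preimage of $\fC_H\subseteq[E/E']$ \cite[Sect.~4]{OT1}. On a model $T$ for $\fc$, the saturated image of $E'$ is an isotropic subbundle $B'\subseteq E|_T$ with $B'^\perp/B'=\bOb_T$. The preimage of $\Gamma_T$ in $B'^\perp$ maps projectively and birationally onto the component of $C$ corresponding to $\fc$. By (E1) and (E3), this component contributes $m_\fc\,p_*\sqrt{0}^{\,!}_{\bOb_T}[\Gamma_T]$. Summing over $\fc$ proves the claim.
\end{proof}

\subsection{Restriction to smooth divisors}

Let $X$ be projective, $D\subseteq X$ a smooth divisor, and $L=\oO_X(D)$. Write $H_X$ and $H_D$ for the Hilbert schemes of $n$ points. The equation of $D$ induces a section of $L^{[n]}$ whose zero scheme is $\iota:H_D\hookrightarrow H_X$ \cite[Prop.~2.4]{CK}. The next result extends Park's Lefschetz principle for points \cite{Park} to arbitrary $X$.

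\begin{prop}\label{lefschetz}
With $N=(K_X|_D)^{1/2}$, we have
$$e(L^{[n]})\cap[H_X]^{\vir}=\iota_*[H_D]^{\vir}_N.$$
\end{prop}
\begin{proof}
We first show that everything is locally a product along $H_D$. Let $Z\subseteq D$, and choose a chart at $Z$ in which $D$ is given by $x_4=0$. Then $(x_1,x_2,x_3)$ is a chart for $D$. Let $G$ be an $n$-dimensional space of polynomials in $x_1,x_2,x_3$ which maps isomorphically onto $H^0(\oO_Z)$. It acts on $\CC^4$ by $x_4\mapsto x_4+g$.

Subschemes near $x(Z)$ are graphs of functions on subschemes of $\CC^3$. The action therefore identifies a neighbourhood of $x(Z)$ in $\Hilb^n(\CC^4)$ with $G\times H'$, where $H'\subseteq\Hilb^n(\CC^3)$ is open. In particular, $\iota$ is a regular embedding of codimension $n$, and $e(L^{[n]})\cap(-)=\iota_*\iota^!$.

The complex $\sE$ and the cone are $G$-equivariant, and $G$ is connected. So the minimal models $T$, the bundles $\bOb_T$ and the cones $\Gamma_T$ are \'etale locally products of $G$ with their restrictions to $H_D$. It follows that $\iota^![\Gamma_T\otimes\theta]$ is the fundamental cycle of the restricted cone. Also, the intrinsic normal cone of $G\times H'$ is the product of those of $G$ and $H'$. Hence the components of the restrictions of the components of $\fC_{H_X}$ correspond exactly to the components $\fc'$ of $\fC_{H_D}$, with the same multiplicities.

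Along $H_D$ we have $X_4=0$, so the Koszul complex splits:
\begin{equation}\label{split}
\sK_X^i=\sK_D^i\oplus\sK_D^{i-1}\wedge e_4.
\end{equation}
Let $T'$ be the component of $T\times_{H_X}H_D$ belonging to $\fc'$. By \eqref{split}, the ideals of minors for $D$ are factors of those for $X$. They are therefore invertible on $T'$, and $T'$ is a model for $\fc'$.

The first summand of \eqref{split} induces an embedding of vector bundles
$$\bOb^D_{T'}\hookrightarrow\bOb^X_T|_{T'}.$$
It is given by push-forward of extensions from $D$ to $X$. So it is $\aA$-linear, independent of the chart, and compatible with obstruction classes. By Lemma \ref{jets}, it identifies $\Gamma^D_{T'}$ with the corresponding component of the restricted cone.

Thus, after twisting by $\theta$, this component lies in $\Lambda:=\bOb^D_{T'}\otimes\theta$. The preimage of $\Lambda$ in $\sK_X^2$ is
$$\ker b_D^2\ \oplus\ (\operatorname{im}b_D^0)\wedge e_4.$$
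This is maximal isotropic, since $b_D^0$ and $b_D^2$ are dual. It meets the positive subbundle \eqref{positive}, which is $\sK_D^2$, in $\ker b^2_D$. By (K3) this intersection has codimension $n^2-n$, which is even. So $\Lambda$ is positive, and (E1) and (E2) give
$$\iota^![H_X]^{\vir}=\sum_{\fc'}m_{\fc'}\,p_*\,0^!_{\bOb^D_{T'}\otimes\theta}[\Gamma^D_{T'}\otimes\theta]=[H_D]^{\vir}_N.$$
Pushing forward by $\iota$ finishes the proof.
\end{proof}

\subsection{The generating series}

\begin{thm}\label{main}
For every smooth projective 4-fold $X$ and every line bundle $L$ on $X$,
$$\sum_{n\geqslant0}q^n\,\nu_*\Big(e(L^{[n]})\cap[\Hilb^n(X)]^{\vir}\Big)=M(-q)^{c_1(L)\,\gamma(X)}$$
in $\prod_nA_0(\Sym^nX)\,q^n$.
\end{thm}
\begin{proof}
Suppose first that $L=\oO_X(D)$ for a smooth connected divisor $i:D\hookrightarrow X$. By Proposition \ref{lefschetz} and Theorem \ref{three}, the left hand side is $M(-q)^{z}$, where
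$$z=i_*\,c_3\big(T_D\otimes K_D\otimes K_X^{-1/2}\big).$$
Let $\epsilon_1,\epsilon_2,\epsilon_3$ be the Chern roots of $T_D$, and let $\epsilon_4=c_1(L|_D)$. These are the Chern roots of $T_X|_D$. In the notation of Example \ref{roots},
$$c_1(K_D\otimes K_X^{-1/2})=\epsilon_4-\tfrac12c_1,\qquad\epsilon_i+\epsilon_4-\tfrac12c_1=\delta_i+\delta_4.$$
By \eqref{gamma}, $z=i_*i^*\gamma(X)=c_1(L)\,\gamma(X)$, as required.

Now let $L$ be arbitrary and let $G$ be ample. By Bertini's theorem, the formula holds for $L\otimes G^k$ with $k\gg0$. Represent $[\Hilb^n(X)]^{\vir}$ by a cycle, and apply Lemma \ref{splitting} with $F=\aA$ to each of its components. This shows that the coefficient of $q^n$ on the left is polynomial in $k$. The same is clear on the right, so the formula holds for $k=0$.
\end{proof}

Taking degrees gives Theorem \ref{intro main}.

\begin{rmk}
The exponent is a characteristic class of $X$ because the cubic $\prod_{i=1}^3(\epsilon_i+\lambda)$ is symmetric in $\epsilon_1,\ldots,\epsilon_4$ for $\lambda=\epsilon_4-c_1/2$. No linear form $\lambda$ makes it symmetric in $d\geqslant5$ variables. Indeed, the alternating group would permute the three factors up to scalars. Being simple and non-abelian, it would fix each of them, and hence fix $\epsilon_1-\epsilon_2$. In this sense the formula stops at dimension four.
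\end{rmk}

\appendix
\section{Explicit calculation for two points}

We check the local form of Theorem \ref{main} for $n=2$ by torus localization. This calculation is independent of Section \ref{sec3} and is not used in the proofs.

Let $(\CC^*)^4$ act on $\CC^4$ with tangent weights $\epsilon_1,\ldots,\epsilon_4$, subject to \emph{no} relation. Let $c_i$ be their elementary symmetric functions, and define $\gamma$ and $\delta_i$ as in \eqref{gamma}. Let $L$ have weight $m$, and put $z=m\gamma/c_4$. The coefficient of $q^2$ in $M(-q)^z$ is $z(z+5)/2$.

The fixed points of $\Hilb^2(\CC^4)$ are the ideals $I_i=(x_i^2,\,x_l:l\neq i)$. At $I_i$, the tangent weights are $\epsilon_i$, $2\epsilon_i$, and $\epsilon_l$, $\epsilon_l-\epsilon_i$ for $l\neq i$. The weights of $L^{[2]}$ are $m$ and $m-\epsilon_i$.

The subscheme is a complete intersection, so $\Ob_Z$ is the second exterior power of its normal module. The products of the three normal directions $l\neq i$ generate a maximal isotropic submodule. It is positive, because it meets the positive subspace $\Ext^2_D(\oO_Z,\oO_Z)$ of a coordinate hyperplane $D\supseteq Z$ in codimension four. After twisting by $K^{1/2}$, its weights are $-(\delta_i+\delta_l)$ and $-(\delta_i+\delta_l+\epsilon_i)$ for $l\neq i$. The fixed point therefore contributes $zS_i/2$, where
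$$S_i=\frac{m-\epsilon_i}{\epsilon_i}\prod_{l\neq i}\frac{2\epsilon_i+\epsilon_l-c_1/2}{\epsilon_l-\epsilon_i}.$$

Consider the rational function
$$\frac{m-u}{u\,(3u-c_1/2)}\prod_{l=1}^4\frac{2u+\epsilon_l-c_1/2}{\epsilon_l-u}.$$
Its residue at $u=\epsilon_i$ is $-S_i$, and its residue at $u=c_1/6$ is $2m/c_1-1/3$. Since $\prod_l(\epsilon_l-c_1/2)=c_4-c_1\gamma/2$, its residue at $u=0$ is $z-2m/c_1$. The expansion at infinity shows that the residues sum to $-16/3$. Hence $\sum_iS_i=z+5$, and the integral equals $z(z+5)/2$.

\end{document}
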